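\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,geometry,enumerate}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\def\D{\Delta_f}
\def\na{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\varepsilon}
\def\bg{\bar g}
\def\bv{\bar v}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Four-dimensional steady Ricci solitons with non-abelian fundamental group at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct complete, simply connected, $\kappa$-noncollapsed steady gradient Ricci solitons in dimension four whose tangent flow at infinity is $(\mathbb S^3/\Gamma)\times\mathbb R$ with $\Gamma$ non-abelian. Groups of dihedral, tetrahedral, octahedral and icosahedral type all occur, and the isometry group of each soliton is one-dimensional. The same manifolds carry expanding gradient solitons asymptotic to the flat cones $\mathbb R^4/\Gamma$, which admit no smooth K\"ahler expander. As a main tool, we prove that every $4$-dimensional steady or expanding gradient soliton whose curvature operator is nonnegative on self-dual $2$-forms is linearly stable.
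\end{abstract}

\section{Introduction}

In this paper a gradient Ricci soliton is a connected oriented Riemannian manifold $(M^4,g)$ with a function $f$ such that
\begin{equation}\label{soliton}
\Ric+\na^2f=-\tfrac{\ep}{2}g
\end{equation}
for a constant $\ep\ge0$. It is \emph{steady} when $\ep=0$ and \emph{expanding} when $\ep>0$. Noncollapsed steady solitons are the expected models for Type II singularities of the Ricci flow, and expanding solitons describe how the flow comes out of a conical singularity.

In dimension three the Hamilton--Ivey estimate makes every complete steady soliton nonnegatively curved, and Brendle \cite{Br13} showed that the Bryant soliton is the only nonflat noncollapsed one. In dimension four, Deng \cite{Den26} and Fang \cite{Fan26} recently proved that the noncollapsed steady solitons with positive curvature operator are the Bryant soliton and Lai's flying wings \cite{Lai20}. Without a curvature assumption, positivity can only be expected near infinity. The following result of Chan--Ma--Zhang, which builds on Bamler--Chow--Deng--Ma--Zhang \cite{BCDMZ21}, is our starting point. Here $r$ is the distance from a fixed point and $\nu$ is Perelman's entropy.

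\begin{Theorem}\cite[Theorem 1.7]{CMZ21}\label{known}
Let $(M^4,g,f)$ be a complete non-Ricci-flat steady gradient Ricci soliton with proper potential, $R\le C/(r+1)$ and $\nu(M,g)>-\infty$. Then its tangent flow at infinity is $(\mathbb S^3/\Gamma)\times\mathbb R$ for a finite group $\Gamma$, and its curvature operator is positive outside a compact set.
\end{Theorem}

This leaves open which groups $\Gamma$ occur, and what can lie inside the compact set. The smooth examples we have found in the literature are the Bryant soliton, Appleton's $U(2)$-invariant solitons on $O(-k)$ with $\Gamma=\mathbb Z_k$, $k\ge3$ \cite{Ap17}, and free $\mathbb Z_2$-quotients of the latter. Several rigidity theorems single out these examples. Chan--Lai \cite{CL26} showed that an asymptotically cylindrical steady soliton with trivial $\Gamma$ is the Bryant soliton. Deng--Wang \cite{DW26} showed that there are no other non-Ricci-flat noncollapsed examples of cohomogeneity one; see also Law \cite{Law25,Law26}.

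We show that the class in Theorem \ref{known} contains solitons of a quite different kind. Fix integers $k_1,k_2,k_3\ge2$ with $\sum 1/k_j>1$, that is, one of the triples
\[
(2,2,n),\quad(2,3,3),\quad(2,3,4),\quad(2,3,5).
\]
Take three Hopf fibres in $\partial B^4$ with pairwise linking number $-1$, and attach $2$-handles along them with framings $-1-k_j$. Let $M(k_1,k_2,k_3)$ be the interior of the resulting manifold. It is simply connected and has $b_2=3$. The boundary is Seifert fibred over $\mathbb S^2(k_1,k_2,k_3)$ and is a space form $\mathbb S^3/\Gamma$. The group $\Gamma$ is non-abelian and maps onto the dihedral, tetrahedral, octahedral or icosahedral group, respectively. For $(2,3,5)$ it is the product of the binary icosahedral group with $\mathbb Z_{61}$.

We write $A:\Lambda^+\to\Lambda^+$ for the self-dual block of the curvature operator.

\begin{Theorem}\label{main}
Each $M=M(k_1,k_2,k_3)$ carries a complete steady gradient Ricci soliton $(g,f)$ with the following properties.
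\begin{enumerate}[(1)]
\item It is asymptotic, at an exponential rate and with all derivatives, to the quotient of the Bryant soliton by $\Gamma$. In particular, $f$ is proper and $R\sim r^{-1}$.
\item It is $\kappa$-noncollapsed, $\nu(M,g)>-\infty$, and its tangent flow at infinity is $(\mathbb S^3/\Gamma)\times\mathbb R$.
\item It satisfies $A>0$ and is linearly stable.
\item The identity component of its isometry group is a circle.
\end{enumerate}
\end{Theorem}

\begin{Remark}
To our knowledge, these are the first simply connected noncollapsed non-Ricci-flat steady solitons in dimension four with non-abelian fundamental group at infinity, and the first with only one Killing field. The folklore conjecture recorded in \cite{DW26} predicts cohomogeneity one when $\mathbb S^3/\Gamma$ is homogeneous. Our space forms are not homogeneous, so they show that this hypothesis cannot be dropped. We do not prove that our solitons are unique, or that they occur as blow-up limits of compact Ricci flows.
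\end{Remark}

The steady solitons are obtained as limits of expanders. Expanders asymptotic to a flat cone $\mathbb R^4/\Gamma$ are of independent interest, since they resolve orbifold singularities; see \cite{BC23,BCC26}. By Conlon--Deruelle--Sun \cite[Corollary C]{CDS19}, a smooth K\"ahler one can exist only for cyclic $\Gamma$.

\begin{Theorem}\label{expander}
Each $M(k_1,k_2,k_3)$ carries a complete expanding gradient Ricci soliton with $A\ge0$ and $R>0$ which is smoothly asymptotic to the flat cone $\mathbb R^4/\Gamma$.
\end{Theorem}

Both theorems rest on an estimate for the operator $Lh=\D h+2\Rm(h)$ on symmetric $2$-tensors, where $\D=\Delta-\na_{\na f}$ and the sign is such that $\Rm(g)=\Ric$. We regard $W^+$ as an endomorphism of $\Lambda^+$.

\begin{Theorem}\label{stable}
Let $(M^4,g,f)$ satisfy \eqref{soliton}; completeness is not required. Suppose that $A\ge0$, or more generally that $R\ge2\sqrt6\,|W^+|$. Then every compactly supported symmetric $2$-tensor $h$ satisfies
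\[
\int_M\la Lh,h\ra e^{-f}\le-\ep\int_M|h|^2e^{-f}.
\]
\end{Theorem}

\begin{Remark}
No condition is imposed on $W^-$ or on the traceless Ricci tensor. K\"ahler metrics with $R\ge0$ are the borderline case of the hypothesis. Stability of steady and expanding K\"ahler solitons is due to Naff--Ozuch \cite{NO25}, who use weighted self-dual Weitzenb\"ock formulas, and to Lavoyer--Thompson \cite{LT26}. For Einstein metrics, Fine--Krasnov--Singer \cite{FKS21} found that a condition on $A$ alone gives local rigidity. Steady solitons with half nonnegative isotropic curvature were studied by Cao--Xie \cite{CX24}.
\end{Remark}

Let us describe the construction. As in Deruelle \cite{Der16} we deform expanders by the continuity method, and as in Lai \cite{Lai20} we pass to a steady limit. The difficulty is that $M$ carries no known soliton to start from. We therefore start from the Gaussian expander on $\mathbb R^4$ and change the topology along the way. A circle-invariant metric is described by fields on the orbit space, where each fixed point appears as a point charge. The soliton equation makes sense for arbitrary real values of these charges. We first give the asymptotic cone three edges. We then bring in one fixed point from infinity along each edge, with a small charge, using an explicit K\"ahler model; the three models are K\"ahler for different complex structures. Next we increase the charges until they come from a genuine metric on $M$. Finally we let $\ep\to0$. The condition $A\ge0$ persists along the whole path. It gives openness through Theorem \ref{stable}, and it excludes Ricci-flat bubbles.

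Section 2 contains the proof of Theorem \ref{stable}. In Section 3 we introduce real charges and the model ends. Openness and compactness are established in Sections 4 and 5, and Theorems \ref{main} and \ref{expander} are proved at the end of Section 5.

\section{Linear stability in the 4-dimensional case}

We put $v=-f$, so that $\na^2v=\Ric+\frac\ep2g$ and $\D=\Delta+\na_{\na v}$. The curvature operator is normalized to be the identity on the unit sphere. Thus $A=W^++\frac R{12}$ and $\tr A=\frac R4$. Let $B:\Lambda^-\to\Lambda^+$ be the off-diagonal block and $A^\#$ the adjugate of $A$. We shall use the standard identities
\begin{gather}
\Delta v=R+2\ep,\qquad R+|\na v|^2-\ep v=\text{const},\qquad L\Ric=-\ep\Ric,\qquad\dv(e^v\Rm)=0,\label{ids}\\
-\D A=\ep A+2(A^2+2A^\#+BB^t),\label{Aeq}
\end{gather}
the last of which is Hamilton's equation \cite{Ham86}. Integration by parts gives, for any compactly supported tensor $u$,
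\begin{equation}\label{conj}
\int|\na u|^2e^v=\int|\na(e^{v/2}u)|^2+\int\left(\tfrac12\Delta v+\tfrac14|\na v|^2\right)|u|^2e^v.
\end{equation}

We identify traceless symmetric $2$-tensors isometrically with $\Lambda^+\otimes\Lambda^-$, and view them as anti-self-dual $2$-forms with values in $\Lambda^+$. The traceless Ricci tensor $E$ corresponds to $2B$. Likewise $A$ is a self-dual $2$-form with values in $\Lambda^+$. If $\xi$ is a $1$-form and $\zeta$ is self-dual or anti-self-dual, then
\begin{equation}\label{wedge}
|\xi\wedge\zeta|^2=\tfrac12|\xi|^2|\zeta|^2.
\end{equation}
Let $d$ be the exterior covariant derivative, and set
\[
\mathcal D\zeta=d\zeta+\tfrac12dv\wedge\zeta,\qquad q(h,h')=\int\big(\la\na h,\na h'\ra-2\la\Rm(h),h'\ra-\ep\la h,h'\ra\big)e^v.
\]

\begin{Lemma}\label{weitz}
We have $\mathcal DE=dv\wedge A$. Moreover, if $\zeta$ is traceless and compactly supported, then
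\begin{equation}\label{qzeta}
q(\zeta,\zeta)=\int\left(2|\mathcal D\zeta|^2+2\la(\tr A-A)\zeta,\zeta\ra+\tfrac14|\na v|^2|\zeta|^2\right)e^v.
\end{equation}
\end{Lemma}

\begin{proof}
The Bianchi identity gives $d(A+B)=0$, and the last identity in \eqref{ids} gives $d(e^v(A-B))=0$. Eliminating $dA$, we get $2dB+dv\wedge B=dv\wedge A$, which is the first claim.

Since $|d\zeta|=|d^*\zeta|$, the Weitzenb\"ock formula for bundle-valued $2$-forms reads
\[
2\int|d\zeta|^2=\int|\na\zeta|^2-2\la W^-\zeta,\zeta\ra+\tfrac R3|\zeta|^2+b\tr(E\zeta^2).
\]
The last term comes from the anti-self-dual part $B$ of the curvature of $\Lambda^+$. It has this form, with a universal constant $b$, because $\tr(E\zeta^2)$ is the only $SO(4)$-invariant that is linear in $E$ and quadratic in $\zeta$. On $\mathbb S^3\times\mathbb S^1$ the tensor $\zeta=E=\mathrm{diag}(\frac12,\frac12,\frac12,-\frac32)$ is parallel, so $6-3b=0$ and $b=2$. On the other hand, diagonalizing $\zeta$ gives
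\[
\la\Rm(\zeta),\zeta\ra=\la(W^++W^-)\zeta,\zeta\ra-\tr(E\zeta^2)-\tfrac R{12}|\zeta|^2.
\]
Hence $\int|\na\zeta|^2-2\la\Rm(\zeta),\zeta\ra=\int2|d\zeta|^2-2\la A\zeta,\zeta\ra$. We apply this to $e^{v/2}\zeta$, and use \eqref{conj} and $\frac12\Delta v=2\tr A+\ep$, to obtain \eqref{qzeta}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{stable}}]
The hypothesis is equivalent to $|A|\le\tr A$. It follows from $A\ge0$, and it implies $\tr A-A\ge0$. If $R$ vanishes somewhere, then $\Ric\equiv0$ by the strong maximum principle. In that case $L$ preserves the decomposition into pure trace and traceless parts, and the claim follows from \eqref{conj} and \eqref{qzeta}.

Suppose now that $R>0$. Write $h=u\Ric+\zeta$ with $u=\tr h/R$, so that $\zeta$ is traceless. By \eqref{ids}, $q(\Ric,\cdot)$ vanishes on compactly supported tensors. Therefore
\[
q(u\Ric,u\Ric)=\int|\na u|^2|{\Ric}|^2e^v=\int\left(2|du\wedge E|^2+\tfrac14R^2|\na u|^2\right)e^v
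\]
and
\[
q(u\Ric,\zeta)=q(u\Ric,\zeta)-q(\Ric,u\zeta)=\int\big(\la du\otimes\Ric,\na\zeta\ra-\la\na\Ric,du\otimes\zeta\ra\big)e^v.
\]
As $\zeta$ is traceless, we may replace $\Ric$ by $E$ in the last integral, which then equals $q(uE,\zeta)-q(E,u\zeta)$. Polarizing \eqref{qzeta} and using $\mathcal DE=dv\wedge A$, we find
\[
q(u\Ric,\zeta)=2\int\big(\la du\wedge E,\mathcal D\zeta\ra-\la dv\wedge A,du\wedge\zeta\ra\big)e^v.
\]
By \eqref{wedge},
\[
4|\la dv\wedge A,du\wedge\zeta\ra|\le2|A||\na u||\na v||\zeta|\le4|A|^2|\na u|^2+\tfrac14|\na v|^2|\zeta|^2.
\]
Adding up the three contributions gives
\[
q(h,h)\ge\int\Big(2|\mathcal D\zeta+du\wedge E|^2+2\la(\tr A-A)\zeta,\zeta\ra+4\big((\tr A)^2-|A|^2\big)|\na u|^2\Big)e^v\ge0.\qedhere
\]
\end{proof}

A second consequence of $A\ge0$ will be used to exclude bubbles.

\begin{Lemma}\label{nobubble}
Let $N^4$ be complete, Ricci-flat and of Euclidean volume growth. Suppose that $N$ is a smooth pointed limit of possibly incomplete solitons with $\ep_i>0$ and $A\ge0$. Then $N$ is flat.
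\end{Lemma}

\begin{proof}
Let $\Sigma$ be a closed oriented immersed minimal surface in one of the solitons. Take an oriented orthonormal frame with $e_1,e_2$ tangent to $\Sigma$. Let $K_{ab}$ be the sectional curvatures and $K^\perp=\la\Rm(e_1\wedge e_2),e_3\wedge e_4\ra$. Evaluating $\tr A-A\ge0$ on $e_1\wedge e_2+e_3\wedge e_4$ gives $K_{13}+K_{14}+K_{23}+K_{24}\ge2K^\perp$. By the Gauss and Ricci equations, the curvatures of the tangent and normal bundles are $K_{12}-\frac12|\mathrm{II}|^2$ and at most $K^\perp+\frac12|\mathrm{II}|^2$, respectively. Thus
\begin{equation}\label{adj}
0=\int_\Sigma\Delta_\Sigma v=\int_\Sigma(R_{11}+R_{22}+\ep_i)>4\pi\big(\chi(T\Sigma)+\chi(T^\perp\Sigma)\big).
\end{equation}

Suppose that $N$ is not flat. It is ALE \cite{BKN89,CN15}, and its fundamental group is finite by volume comparison. Since $A\ge0$ and $\tr A=0$, we have $A=0$, so the universal cover is a hyperk\"ahler ALE space. By Kronheimer's classification \cite{Kro89}, for a suitable parallel complex structure it contains a smooth rational curve with normal bundle $O(-2)$. The Jacobi fields of a compact holomorphic curve are the holomorphic sections of its normal bundle \cite{Sim68}, so this curve is a nondegenerate minimal sphere. By the implicit function theorem, it persists as an immersed minimal sphere in the solitons for large $i$. It has $\chi(T\Sigma)+\chi(T^\perp\Sigma)=0$, contradicting \eqref{adj}.
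\end{proof}

\section{Real charges and the model ends}

Let $\mathbb C^2_k$ denote $\mathbb C^2$ with the circle action $(e^{i\theta}z_1,e^{-ik\theta}z_2)$, and put $M_0=\mathbb C^2_1$. A free orbit in the unit sphere of $\mathbb C^2_k$ is unknotted, and its linking number with a nearby orbit is $-k$. Hence $M=M(k_1,k_2,k_3)$ is obtained by gluing the unit balls of the $\mathbb C^2_{k_j}$ to that of $M_0$, equivariantly, along solid tori around free orbits in the boundaries. This gives a circle action on $M$ with four fixed points $p_0,\dots,p_3$, modelled on $\mathbb C^2_{k_j}$ with $k_0=1$. We call them \emph{nuts}.

Let $Q$ be the orbit space of $M$ or of $M_0$. It is homeomorphic to $\mathbb R^3$, and the complement $Q^\circ$ of the nuts is an orbifold. In the case of $M$, its singular set consists of three rays of orders $k_j$, running from $p_j$ to infinity. An invariant metric has the form $g_Q+\phi^2\eta^2$ for a connection form $\eta$, and so determines a triple $(g_Q,\phi,d\eta)$ on $Q^\circ$.

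\begin{Definition}
A \emph{charged metric} consists of an orbifold metric $g_Q$, a positive function $\phi$ and a closed $2$-form $\Omega$ on $Q^\circ$, with the following property. For each nut $p_j$ there is a constant $\lambda_j>0$ such that $(g_Q,\lambda_j\phi,\Omega/\lambda_j)$ comes from a smooth invariant metric near $p_j$. We always require $\lambda_1=\lambda_2=\lambda_3$.
\end{Definition}

This is close in spirit to Swann's twist construction \cite{Swa10}. The flux of $\Omega$ out of $p_j$ is $2\pi\lambda_j/k_j$, for a suitable orientation of $Q$. Locally, a charged metric is a Riemannian $4$-manifold with a Killing field $K$ of length $\phi$. Over an orbifold chart we take $g_Q+\phi^2(d\theta+\alpha)^2$ with $d\alpha=\Omega$ and $K=\partial_\theta$. Near $p_j$ we take the given smooth metric, and $K$ is $\lambda_j^{-1}$ times the generator of the action. Multiplying $K$ by a constant divides $\Omega$ and all the $\lambda_j$ by that constant.

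The transition maps are defined up to the flow of $K$. Hence $K$-invariant tensors are globally defined, and \emph{all tensors are assumed to be $K$-invariant from now on}. The soliton equation, the maximum principle and pullback by the exponential map make sense as usual. Balls and distances are taken in $Q$, and integrals are taken with respect to $d\mu=\phi\,d\mathrm{vol}_{g_Q}$. The divergence theorem holds for $\mu$, and hence so does Theorem \ref{stable}. The density of $\mu$ in polar coordinates is the Jacobian of the normal exponential map of an orbit, so the $4$-dimensional Bishop--Gromov relative volume comparison also holds for $\mu$.

\begin{Lemma}\label{genuine}
Let $U\subset Q$ be open and $\lambda>0$. Suppose that $\lambda_j=\lambda$ for each nut in $U$, and that every other nut can be joined to infinity in $Q\setminus U$. Then over $U$ the charged metric is a genuine invariant metric, for which $K$ has period $2\pi\lambda$.
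\end{Lemma}

\begin{proof}
Let $\eta_0$ be any connection form. The space $H^2(Q^\circ;\mathbb R)$ has a basis dual to small spheres around the nuts. The class of $\Omega/\lambda-d\eta_0$ involves only the basis elements of the nuts outside $U$, and these vanish on $U\cap Q^\circ$. So $\Omega/\lambda$ is the curvature of a connection there. Near a nut, this connection is gauge equivalent to the one of the given smooth metric.
\end{proof}

We next describe the local K\"ahler models. On $\mathbb C^2$ put $s_a=|z_a|^2/4$ and $\theta_a=\arg z_a$, so that the Gaussian expander with $\ep=1$ has $v=s_1+s_2$. For $D>0$ define elliptic coordinates $x\ge0\ge y\ge-D$ by
\[
s_1=-xy/D,\qquad s_2=(x+D)(y+D)/D.
\]
Then $v=x+y+D$ and $x\ge s_1$. For $\beta>0$ let
\[
\Pi(t)=t(t+D),\qquad\Theta(x)=\Pi(x)-\Pi(\beta)e^{\beta-x},\qquad\vartheta_t=\big((t+D)d\theta_2-t\,d\theta_1\big)/D,
\]
and consider on $\{x\ge\beta\}$ the metric
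\begin{equation}\label{nut}
(x-y)\left(\frac{dx^2}{\Theta(x)}-\frac{dy^2}{\Pi(y)}\right)+\frac4{x-y}\left(\Theta(x)\vartheta_y^2-\Pi(y)\vartheta_x^2\right).
\end{equation}
This is an orthotoric K\"ahler metric \cite{ACG03} with moment maps $2s_1,2s_2$; for solitons obtained from this ansatz, see \cite{AC23,Cif24}. Replacing $\Theta$ by $\Pi$ gives the flat metric.

To check that \eqref{nut} is an expander with the same function $v$, note that a toric K\"ahler metric satisfies $(\Ric+\frac12g-\na^2v)(\na s_a)=-\frac12d(\D s_a-s_a)$. For a function of $x$ and $y$ we have
\[
(x-y)\D u=(\Theta u_x)_x+\Theta u_x-(\Pi(y)u_y)_y-\Pi(y)u_y.
\]
Since $s_a$ is affine in $x$ and $\Theta'+\Theta=\Pi'+\Pi$, we get $\D s_a=s_a+1$, as in the flat case. So \eqref{soliton} holds with $\ep=1$, and
\[
R+|\na v|^2=v,\qquad R=\Delta v-2=\frac{\Pi(\beta)e^{\beta-x}}{x-y}>0.
\]
In particular $A=\mathrm{diag}(0,0,R/4)\ge0$.

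The metric closes up smoothly along $\{y=0\}$ and $\{x=\beta\}$, where the rotation fields of period $2\pi$ are $\partial_{\theta_1}$ and $Y=((\beta+D)\partial_{\theta_1}+\beta\partial_{\theta_2})/\Theta'(\beta)$, respectively. Given an integer $k\ge2$, we determine $\beta$ by $\beta(\beta+D)=(k-1)(2\beta+D)$. With $\psi=\theta_1+\theta_2$ we then have
\[
d\psi(Y)=\frac1k,\qquad\partial_{\theta_1}-\partial_{\theta_2}=\frac{2\beta+D}\beta\,(\partial_{\theta_1}-kY).
\]
Take $K=a(\partial_{\theta_1}-\partial_{\theta_2})$ with $a>0$, and let $\psi$ have period $2\pi/k$. Then, on $\{y>-D\}$, the orbit space is smooth along $\{x=\beta\}$ and has a singular ray of order $k$ along $\{y=0\}$. The corner is a nut modelled on $\mathbb C^2_k$, with constant
\begin{equation}\label{charge}
\lambda=\frac{\beta}{a(2\beta+D)}.
\end{equation}
By the curvature formulas in \cite{ACG03}, the components of $\Rm$ in the natural orthonormal frame are constant linear combinations of $(\Theta-\Pi)^{(l)}(x)/(x-y)^{3-l}$, $l=0,1,2$. As $D\to\infty$ we have $\beta\to k-1$, and hence
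\begin{equation}\label{nutcurv}
|{\Rm}|\le\frac{CD}{1+|v-D|}.
\end{equation}
In this limit the nut goes to infinity, and \eqref{nut} converges locally smoothly to
\begin{equation}\label{edge}
\frac{ds_1^2}{s_1-\beta e^{\beta-s_1}}+4(s_1-\beta e^{\beta-s_1})d\theta_1^2+|dz_2|^2,\qquad s_1\ge\beta=k-1.
\end{equation}
This is the product of $\mathbb C$ with the $2$-dimensional expander of cone angle $2\pi/k$. Unlike the nut, it makes sense for every real $k\ge1$. It depends smoothly on $k$ and is flat for $k=1$.

We now assemble the ends. For $t\in(0,1]$, let $X_t$ be the double of the spherical triangle of curvature $4$ with angles $\pi/k_j(t)$, where $1/k_j(t)=1-t+t/k_j$. The polar triangle, on the unit sphere, has sides $t\pi(1-1/k_j)$. These satisfy the strict triangle inequalities and have sum less than $2\pi$. Hence $X_t$ exists, and as $t\to0$ it converges to a round sphere $X_0$ with three distinct marked points. Consider the triples
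\begin{equation}\label{warp}
g_Q=dr^2+b(r)^2g_{X_t},\qquad\phi=a\,b(r),\qquad\Omega=2a^{-1}d\mathrm{vol}_{X_t},
\end{equation}
where $a$ is always chosen so that the total flux is $2\pi\sum\lambda_j/k_j$, the sum being over the nuts. Away from the vertices, \eqref{warp} is locally isometric to $dr^2+b^2g_{\mathbb S^3}$. When $b=r$, the cone over a disc around the $j$th vertex is a flat sector $\{s_1<\gamma v\}\subset\mathbb C^2$, with $K=a(\partial_{\theta_1}-\partial_{\theta_2})$ and with $\psi$ of period $2\pi/k_j(t)$. We fix a small $\gamma>0$ independent of $t$. To \emph{insert} \eqref{nut} or \eqref{edge} means to use it on $\{s_1\le\gamma v/3\}$ and to interpolate to the flat metric with a cutoff function of $s_1/v$. The \emph{model ends} $(\bg,\bv)$, defined for large $\bv$, are the following.
\begin{itemize}
\item[$\mathrm I_t$:] For $t\in[0,1]$, on $M_0$, with $\ep=1$ and $\lambda_0=1$: the cone over $X_t$ with $b=r$ and $\bv=r^2/4$, with \eqref{edge} for $k=k_j(t)$ inserted along the three edges.
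\item[$\mathrm{II}_\lambda$:] For $\lambda\in(0,1]$, on $M$, with $\ep=1$, $\lambda_0=1$ and $\lambda_1=\lambda_2=\lambda_3=\lambda$: the flat cone over $X_1$, with $b=r$ and $\bv=r^2/4$.
\item[$\mathrm{III}_\ep$:] For $\ep\in[0,1]$, on $M$, with all $\lambda_j=1$: the triple \eqref{warp} over $X_1$, where $(b,\bv)$ is Bryant's rotationally symmetric solution of \eqref{soliton} on $\mathbb R^4$ with $R=1-\ep$ and $\bv=0$ at the origin.
\end{itemize}
Note that $\mathrm I_0$ is the end of the Gaussian expander and that $\mathrm{II}_1=\mathrm{III}_1$. For small $\lambda$ we also define the \emph{extended end} of type $\mathrm{II}_\lambda$, by inserting \eqref{nut} along the three edges with $D=D_j$ determined by \eqref{charge}. It contains $p_1,p_2,p_3$. For fixed $\lambda$ it differs from the flat cone by $O(e^{-\bv})$, and it converges locally smoothly to $\mathrm I_1$ as $\lambda\to0$.

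In the interpolation regions we have $x\ge s_1\ge\gamma v/3$ and $0\le1-\Theta/\Pi\le e^{\beta-x}$. Hence there is $c_0\in(0,\frac14)$ such that all these ends satisfy the soliton equation, the identity $R+|\na v|^2=\ep v+1-\ep$ and the inequality $A\ge0$ up to errors $O(e^{-c_0\bv})$. The errors in the two equations satisfy this bound with all derivatives, and all bounds are uniform in the parameters. With $\sigma=|\bar\na\bv|$, the model ends I--III also have the following property, uniformly in the parameters.
\begin{itemize}
\item[(F)] As $\bv(z)\to\infty$, the local models of $(\sigma(z)^2\bg,\bv-\bv(z),z)$ converge smoothly to $\mathbb R^4$ with the linear function $x_4$. Moreover, $\sigma\phi\to\infty$, and the values of $\phi$ on a level set of $\bv$ are comparable.
\end{itemize}
For I and II this is clear. Bryant's solitons \cite{Bry05} depend continuously on $\ep$ and have $\Rm\ge0$. On each of them $R$ decreases to $0$ and $b$ increases to $\infty$, and this is uniform in $\ep$ by Dini's theorem. Together with $\sigma^2=\ep\bv+1-\ep-R$ and Shi's estimates, this gives (F) for III.

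\begin{Definition}
A \emph{solution} of type $\mathrm I_t$, $\mathrm{II}_\lambda$ or $\mathrm{III}_\ep$ is a complete charged soliton with $A\ge0$, on the listed manifold and with the listed constants, which has the following property. The complement of a compact set can be identified $K$-equivariantly with the model end so that $g-\bg$ and $v-\bv$ are $O(e^{-c\bv})$, with all derivatives, for every $c<c_0$.
\end{Definition}

\section{Openness of the continuity path}

\begin{Proposition}\label{open}
The sets of $t\in[0,1]$, $\lambda\in(0,1]$ and $\ep\in(0,1]$ for which a solution of the corresponding type exists are relatively open. If a solution of type $\mathrm I_1$ exists, then solutions of type $\mathrm{II}_\lambda$ exist for all small $\lambda$.
\end{Proposition}

We treat all cases together. Fix a solution, and a sequence of model ends converging locally to its model end. For the last assertion we use the extended ends. We define approximate solutions $(g_i,v_i)$ by using the given solution on $\{v\le T_i\}$, using the $i$th end on $\{v\ge T_i+1\}$, and interpolating in between. Here $T_i\to\infty$ sufficiently slowly.

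When the parameter $\lambda>0$ is changed to $\lambda'$, we first adjust the charges of the given solution. Choose a closed $2$-form $\Omega'$ which equals $\Omega$ near $p_1,p_2,p_3$ and vanishes near $p_0$. We replace $\Omega$ by $\Omega+(\lambda'/\lambda-1)\Omega'$, and we multiply $\phi$ by a function close to $1$ which equals $\lambda/\lambda'$ near $p_1,p_2,p_3$ and $1$ near $p_0$. In every case the fluxes of the two pieces agree on the overlap, so the interpolation is possible.

After scaling and adding constants to the potentials, we may assume that $\ep=1$ and that the exact solitons satisfy $R+|\na v|^2=v-1$. Put
\[
S=\Ric+\tfrac12g-\na^2v,\qquad Z=R-2\Delta v-|\na v|^2+v+3,\qquad\dv_f=e^{-v}\dv e^v.
\]
Then $S$ and $Z$ vanish on the exact solitons, and $\dv_fS=\frac12dZ$ holds for every pair $(g,v)$. Let $\ell\ge0$ be the negative part of the smallest eigenvalue of $A$. By construction, the pairs $(g_i,v_i)$ satisfy
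\begin{equation}\label{error}
\sup e^{cv}\big(|\na^lS|+|\na^lZ|+\ell\big)\to0\quad\text{for all }l\ge0\text{ and }c<c_0.
\end{equation}
The explicit models and \eqref{nutcurv} give two further facts, uniformly in $i$. First,
\begin{equation}\label{poly}
|\na^l{\Rm}|\le C_lv^{1+l/2},\qquad\mu\big(B(z,v(z)^{-1/2})\big)\ge C^{-1}v(z)^{-C},\qquad\mu\{v\le s\}\le Cs^C.
\end{equation}
Second, for each $\delta>0$ there is $\Lambda$ such that
\begin{equation}\label{window}
1+|{\Rm}|\le\delta|\na v|^2\quad\text{outside}\quad\mathcal W=\{\sqrt v\le\Lambda\}\cup\bigcup_j\big\{|\sqrt v-\sqrt{D_j}|\le\Lambda\big\}.
\end{equation}
The last three sets are needed only for the extended ends.

Let $\|u\|_{l,c}$ be the supremum over $z$ of $e^{cv(z)}$ times the scaled $C^{l,1/2}$ norm of $u$ on the ball of radius $C^{-1}v(z)^{-1/2}$ in the tangent space at $z$.

\begin{Lemma}\label{linear}
Let $\mathcal P$ be $L$ or $\D-1$, computed with $(g_i,v_i)$. For all large $i$ and all $0<c'<c<\frac12$, if $\|y\|_{0,c}<\infty$, then $\mathcal Pu=y$ has a unique exponentially decaying solution. It satisfies $\|u\|_{2,c'}\le C\|y\|_{0,c}$, with $C$ independent of $i$.
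\end{Lemma}

\begin{proof}
Let $\mathcal Q(u)=-\int\la\mathcal Pu,u\ra e^v$ for compactly supported $u$. If $\sum\chi_m^2=1$, then
\begin{equation}\label{ims}
\mathcal Q(u)=\sum\mathcal Q(\chi_mu)-\int\sum|\na\chi_m|^2|u|^2e^v.
\end{equation}
Fix a large $s$. Cover $Q$ by $\{v<2s\}$ and four conical sectors of $\{v>s\}$, one around each edge and one away from the edges. There is a subordinate partition with $\sum|\na\chi_m|^2\le C/s$. On the first set, $(g_i,v_i)$ converges to the given solution. On each sector it is within $Ce^{-c_0v/2}$ of an exact soliton with $A\ge0$. Theorem \ref{stable} and \eqref{ims} therefore give, for large $i$,
\begin{equation}\label{gap}
\mathcal Q(u)\ge\tfrac12\int|u|^2e^v.
\end{equation}
For $\D-1$ this is trivial.

Fix $c''\in(c',c)$ and take $\delta$ small in \eqref{window}. If $u$ is supported outside $\mathcal W$, then \eqref{conj} gives $\mathcal Q(u)\ge\int(\frac12+(\frac12-c'')^2|\na v|^2)|u|^2e^v$. Choose functions $\chi_1,\chi_2$ of $\sqrt v$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $\mathcal W$ and $\sum|\na\chi_m|^2\le\frac14$. Since $|\na\sqrt v|\le1$, we can take $\chi_1$ to be supported in at most four intervals of bounded length. Define $\Psi(v)$ by $\Psi(0)=0$, with $\Psi'=\frac12$ on the support of $\chi_1$ and $\Psi'=c''$ elsewhere. Then $c''v\le\Psi\le c''v+C\sqrt v$. By \eqref{ims} and \eqref{gap},
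\[
\mathcal Q(u)\ge\int\left(\tfrac14+(\tfrac12-\Psi')^2|\na v|^2\right)|u|^2e^v.
\]
We apply this to $\omega u$ with $\omega=e^{\Psi-v/2}$ and obtain
\[
-\int\la\mathcal Pu,u\ra e^{2\Psi}=\mathcal Q(\omega u)-\int|\na\omega|^2|u|^2e^v\ge\tfrac14\int|u|^2e^{2\Psi}.
\]
Hence the Dirichlet problems on an exhaustion are solvable, and their solutions subconverge to a solution with $\|e^\Psi u\|_{L^2}\le4\|e^\Psi y\|_{L^2}\le C\|y\|_{0,c}$. By \eqref{poly}, the local elliptic estimates lose only a power of $v$, which is absorbed because $c'<c''$. Uniqueness follows from the same inequality, with a small $c''$ and a cutoff.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{open}}]
We look for $g=g_i+h$ and $v=v_i+w-\frac12\tr h$. Put $\xi=\dv_fh-dw$, where the trace and the divergence are those of $(g_i,v_i)$. The usual variation formulas give
\[
\delta S=-\tfrac12Lh+\na^{\rm sym}\xi+S*h,\qquad\delta Z=-(\D-1)w+\dv_f\xi+S*h.
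\]
We solve the system
\begin{equation}\label{gauged}
S(g,v)=\na^{\rm sym}\xi,\qquad Z(g,v)=\dv_f\xi,
\end{equation}
in which the operators applied to $\xi$ are those of $(g,v)$. Its linearization is $(-\frac12Lh,-(\D-1)w)$, up to terms whose coefficients are small by \eqref{error}. The remainder is quadratic in $(h,w)$ and their first two derivatives, with coefficients bounded by a power of $v$. Choose $c'<c<\min(2c',c_0)$. By Lemma \ref{linear} and the contraction principle, \eqref{gauged} has a solution for large $i$, with $\|(h,w)\|_{2,c'}\to0$. Applying Lemma \ref{linear} repeatedly improves the decay to every rate below $c_0$, and elliptic regularity gives the same for all derivatives.

Substituting \eqref{gauged} into $\dv_fS=\frac12dZ$ gives $\D\xi-\frac12\xi+S(\xi)=0$. Since $|S|<\frac12$ and $\xi\to0$ at infinity, the maximum principle yields $\xi=0$. Thus $(g,v)$ is a gradient soliton.

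It remains to show that $A\ge0$. We use a differential inequality of the type introduced in \cite{BCW19}. Where $\ell>0$, the eigenvalues $a_1=-\ell\le a_2\le a_3$ of $A$ satisfy $(a_2+\ell)(a_3+\ell)\ge0$, so $a_2a_3\ge-\frac14R\ell-2\ell^2$. By \eqref{Aeq},
\[
\D\ell\ge-(1+R+6\ell)\ell
\]
in the sense of distributions. The function $\ell$ decays exponentially, so $\int\D\ell\,d\mu=-\int\ell\,\Delta v\,d\mu=-\int(R+2)\ell\,d\mu$. It follows that $\int(1-6\ell)\ell\,d\mu\le0$. Since $\sup\ell\to0$ by \eqref{error} and the bound on $h$, we have $\ell\equiv0$ for large $i$.
\end{proof}

\section{Compactness and the steady limit}

We begin with a local statement, in which $K$ may have been multiplied by a constant.

\begin{Lemma}\label{local}
Consider a sequence of complete charged solitons with $A\ge0$, $0<\ep_i\le C$ and all $\lambda_j\ge C^{-1}$, with base points $o_i$. Suppose that
\[
(R+|\na v|^2+|\na K|)(o_i)\le C,\qquad\mu(B(o_i,1))\ge C^{-1},\qquad|K|\le C(r)\text{ on }B(o_i,r)\text{ for each }r.
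\]
Then $|{\Rm}|\le C(r)$ on $B(o_i,r)$, and the nuts in this ball have $\lambda_j\le C(r)$. A subsequence of $(g_Q,\phi,\Omega,v-v(o_i))$ converges smoothly in the pointed sense, as orbifolds away from the nuts and equivariantly near the nuts.
\end{Lemma}

\begin{proof}
We normalize $v(o_i)=0$ and work at bounded distance from $o_i$. There $v$, $|\na v|$ and $R$ are bounded by \eqref{ids}, and hence so is $A$. The metric $\tilde g=e^vg$ has
\begin{equation}\label{conf}
\Ric(\tilde g)=\tfrac12dv\otimes dv-\tfrac12(R+3\ep+|\na v|^2)g,
\end{equation}
which is bounded. Volume comparison gives
\begin{equation}\label{vol}
\mu(B(z,\rho))\ge c\rho^4\quad\text{for }\rho\le1.
\end{equation}
At a nut, $\mu(B(p_j,\rho))/\rho^4\to\pi/(4\lambda_j)$ as $\rho\to0$, so $\lambda_j$ is bounded.

The derivative of the $2$-form $\na K$ is $\Rm(\cdot\wedge K)$, up to sign. Hence the derivative of its self-dual part involves only $W^+$ and the Ricci tensor. We apply this to $\tilde g$, for which $K$ is also a Killing field, and integrate from $o_i$. Since $\tilde\na K-\na K=O(|\na v||K|)$, we get
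\begin{equation}\label{selfdual}
|(\na K)^+|\le C.
\end{equation}

Suppose that the curvature is unbounded. By point picking and rescaling, we find points $z_i$ and radii $\rho_i\to\infty$ with $|{\Rm}|(z_i)=1$ and $|{\Rm}|\le4$ on $B(z_i,\rho_i)$. Shi's estimates bound the derivatives of the curvature. In the new scale $\ep_i\to0$ and $|\na v|\to0$, so $\Ric\to0$ as well. We keep the vector field $K$ unchanged. Then \eqref{selfdual} persists, and \eqref{vol} holds for every fixed $\rho$ once $i$ is large. The function $m=|K|+|\na K|$ changes by at most a bounded factor over a unit distance.

\medskip
\noindent\textbf{Case 1:} $m(z_i)\to\infty$. After decreasing $\rho_i$, we may assume that $m\to\infty$ uniformly on $B(z_i,\rho_i)$. Let $y_i$ be any sequence with $\rho_i-d(y_i,z_i)\to\infty$. We pull back by the exponential map at $y_i$ and divide $K$ by $m(y_i)$. A subsequence converges on the unit ball to a Ricci-flat metric with a nontrivial Killing field $K$, and $(\na K)^+=0$ by \eqref{selfdual}.

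A zero of such a field is nondegenerate, so it would be a limit of nuts. But $m$ is bounded at the nuts, because $\lambda_j\ge C^{-1}$. Hence $K$ has no zero. It follows that $|\na\log\phi|$ is bounded over the set of all such limits, and by a diagonal argument its supremum is attained at the centre of one of them.

Since $\na K$ is anti-self-dual, we have $|\na\phi^2|^2=\phi^2|\na K|^2$. Together with $\Delta\phi^2=2|\na K|^2$, this shows that $\phi^{-2}$ is harmonic. So $u=\log\phi^{-2}$ satisfies $\Delta u=-|\na u|^2$. At a maximum of $|\na u|$, the Bochner formula gives $0\ge|\na^2u|^2\ge\frac14|\na u|^4$. Thus in every limit $\phi$ is constant and $K$ is parallel. A Ricci-flat $4$-manifold with a parallel vector field is flat, contradicting $|{\Rm}|(z_i)=1$.

\medskip
\noindent\textbf{Case 2:} $m(z_i)$ is bounded. Then $|(\na K)^+|$ converges to a constant on bounded sets. It vanishes at $p_0$, and it is bounded away from zero at those of $p_1,p_2,p_3$ which stay at bounded distance. Hence, along a subsequence, all nuts at bounded distance from $z_i$ have the same constant $\lambda\in[C^{-1},C]$. If there are no such nuts, we put $\lambda=1$.

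We claim that, for fixed $r_0$ and large $i$, the closed ball $\bar B(z_i,r_0)$ does not separate any of the other nuts from infinity. Otherwise, for $r\gg r_0$, choose points $y,y'$ at distance $r$ from $z_i$ on the two sides. Every minimizing geodesic from $y$ to $B(y',r/2)$ meets the ball. Comparing Jacobians along these geodesics gives
\[
cr^4\le\mu(B(y',r/2))\le Cr\,\mu(B(z_i,r_0+1))\le C(r_0)\,r,
\]
which is false for large $r$.

By Lemma \ref{genuine}, the metrics are genuine over larger and larger balls about $z_i$. The orbit over $z_i$ has bounded length, so \eqref{vol} gives a lower bound $cr^4$ for the volumes of large $4$-dimensional balls. We obtain a complete nonflat Ricci-flat limit with Euclidean volume growth, contradicting Lemma \ref{nobubble}.

\medskip
This proves the curvature bound, and we return to the original scale. By O'Neill's formula and \eqref{vol}, the spaces $Q$ have curvature locally bounded below and do not collapse. Suppose that $\phi(y_i)\to0$ at bounded distance from $o_i$, and pull back by the exponential map at $y_i$. The limit of $K$ is nontrivial by \eqref{vol}. If it vanished along a surface, then the $3$-dimensional limit of the spaces $Q$, which is locally a finite quotient of its orbit space, would have a boundary. This is excluded by Perelman's stability theorem \cite{Kap07}. So the zero is nondegenerate, and $y_i$ approaches a nut. Hence, away from the nuts, $\phi$ is bounded below and the curvature of $g_Q$ is bounded with all its derivatives. The convergence now follows from Cheeger--Gromov compactness.
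\end{proof}

We turn to the ends. On a solution, the difference $\na v-\bar\na\bv$ decays exponentially in $\bv$. By (F), the distortion of the flow of $V=\bar\na\bv$ grows subexponentially. We may therefore change the identification of the ends, by an exponentially small amount, so that $\na v=V$. Explicitly, we flow by $V$ for time $T$, flow back by $\na v$, and let $T\to\infty$. The two flows then extend the identification to the whole model end. For $h=g-\bg$ put $[h]=\sum_{l\le6}\sigma^{-l}|\bar\na^lh|$.

\begin{Lemma}\label{decay}
For each $c\in(0,c_0)$ there are $\delta$, $s_0$ and $C_l$ with the following property. If a solution satisfies $[h]\le\delta$ on $\{\bv\ge s\}$ for some $s\ge s_0$, then
\[
\sigma^{-l}\big(|\bar\na^lh|+|\bar\na^l(v-\bv)|\big)\le C_le^{-c(\bv-s)}\quad\text{on }\{\bv\ge s+1\}\text{ for all }l\ge0.
\]
\end{Lemma}

\begin{proof}
Let $H=\Rm(g)-\Rm(\bg)$, as a $(1,3)$-tensor. Subtracting the soliton equations, and the equations $\D\Rm=-\ep\Rm+\Rm*\Rm$, we get
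\begin{align}
\bar\na_Vh&=2\big(\Ric(g)-\Ric(\bg)\big)+\overline{\Rm}*h+O(e^{-c_0\bv}),\label{transport}\\
(\Delta_g+\na_V)H&=-\ep H+(\overline{\Rm}+H)*H+h*\overline{\Rm}*\overline{\Rm}\notag\\
&\quad-(\Delta_g-\Delta_{\bg}+\na_V-\bar\na_V)\overline{\Rm}+O(e^{-c_0\bv}).\label{Heq}
\end{align}
Fix $c'\in(c,c_0)$. Let $N(u)$ be the supremum over $\{\bv\ge s\}$ of $e^{c'(\bv-s)}$ times the local $C^{2,1/2}$ norm of $u$, measured in the scale $\sigma^{-1}$. Both $N(h)$ and $N(H)$ are finite by the definition of a solution.

By (F), the corresponding weighted $C^{0,1/2}$ norm of the right-hand side of \eqref{Heq} is at most $\eta(N(h)+N(H))+C$, where $\eta\to0$ as $\delta\to0$ and $s_0\to\infty$. Also $(\Delta_g+\na_V)\omega\le-\frac{c'}2\sigma^2\omega$ for $\omega=\sigma^2e^{-c'\bv}$, and $H$ is bounded in $C^4$ near $\{\bv=s\}$. The maximum principle and the Schauder estimates give
\[
N(H)\le C\eta(N(h)+N(H))+C.
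\]
Integrating \eqref{transport} from infinity gives $N(h)\le CN(H)+C$. For small $\eta$ we conclude that $N(h)+N(H)\le C$.

The higher derivatives of $H$ are bounded by Shi's estimates, so they decay at the rate $c$ by interpolation. The estimates for $h$ and $v-\bv$ then follow from \eqref{transport} and $d(v-\bv)=h(V,\cdot)$.
\end{proof}

\begin{Lemma}\label{ends}
There is $s_1$ such that every solution satisfies $|\bar\na^lh|+|\bar\na^l(v-\bv)|\le C_{l,c}\,e^{-c\bv}$ on $\{\bv\ge s_1\}$, for all $l\ge0$ and $c<c_0$. The constants are independent of the solution and of the parameters $t\in[0,1]$, $\ep\in(0,1]$ and $\lambda\in[\lambda_*,1]$, for any fixed $\lambda_*>0$.
\end{Lemma}

\begin{proof}
Take $\delta$ and $s_0$ from Lemma \ref{decay} for $c=c_0/2$. Let $s\ge s_0$ be minimal such that $[h]\le\delta$ on $\{\bv\ge s\}$. It suffices to bound $s$, because Lemma \ref{decay} then applies uniformly for every other $c$ as well.

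Suppose that $s_i\to\infty$ for a sequence of solutions. Pick $o_i\in\{\bv=s_i\}$ with $[h](o_i)=\delta$. Multiply the metrics by $\sigma(o_i)^2$, and normalize $K$ to have length one at $o_i$. By (F), all $\lambda_j$ now tend to infinity. Since $\D|K|^2=2|\na K|^2+\ep|K|^2\ge0$, the maximum principle and (F) bound $|K|$ on each $B(o_i,r)$. So Lemma \ref{local} applies, and no nut stays at bounded distance.

We claim that, for fixed $r$ and large $i$, the ball $\bar B(o_i,r)$ does not separate a nut from infinity. Otherwise we enlarge it to a domain whose boundary converges smoothly. The flux of $\Omega$ through the boundary of a bounded complementary component is then uniformly bounded. But if this component contains a nut, the flux is a nonempty sum of terms $2\pi\lambda_j/k_j$, and so it tends to infinity.

By Lemma \ref{genuine}, the metrics are genuine over larger and larger balls, with a period that we may choose to tend to infinity. In the limit we obtain a complete steady soliton $(N^4,g,v)$ with $R\ge0$ and $R+|\na v|^2=1$. By Lemma \ref{decay}, it contains the half-space $\{x_4\ge0\}\subset\mathbb R^4$, on which $\na v=\partial_{x_4}$ and $g$ approaches the Euclidean metric exponentially in $x_4$.

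We show that $N$ is flat, using Perelman's reduced volume \cite[\S7]{Per02} based at a point $p\in N$. After composing paths with the flow of $\na v$, the $\mathcal L$-length becomes $\int_0^T\sqrt\tau\,(R+|\gamma'-\na v|^2)\,d\tau$. Minimizers exist because $N$ is complete, $R\ge0$ and $|\na v|\le1$. The Jacobian comparison along minimizers is a local computation. Hence the reduced volume is nonincreasing and at most $1$, without any global curvature bound.

Fix $\Lambda$, and then a large $\tau_0$. For $|y|\le\Lambda\sqrt T$, follow a fixed path from $p$ to $\tau_0e_4$ during $[0,\tau_0]$, and then the path
\[
\gamma(\tau)=\tau e_4+\frac{\sqrt\tau-\sqrt{\tau_0}}{\sqrt T-\sqrt{\tau_0}}\,y.
\]
The latter stays in $\{x_4\ge\tau/2\}$. So the reduced distance of $Te_4+y$ is at most $|y|^2/(4T)+o(1)$ as $T\to\infty$. As $\Lambda$ is arbitrary, the reduced volume tends to $1$, and it is therefore identically $1$. In this equality case the reduced distance is the potential of a shrinking soliton structure. Adding $v$ to it gives a function whose Hessian is a positive constant multiple of $g$, so $N$ is flat.

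Equation \eqref{transport} now gives $\partial_{x_4}h=0$ in the limit, and hence $h=0$. By \eqref{transport} and the curvature bounds of Lemma \ref{local}, the convergence of $h$ is smooth up to $\{x_4=0\}$. This contradicts $[h](o_i)=\delta$.
\end{proof}

\begin{Proposition}\label{closed}
The sets of $t\in[0,1]$, $\lambda\in(0,1]$ and $\ep\in(0,1]$ for which a solution of the corresponding type exists are relatively closed.
\end{Proposition}

\begin{proof}
Take a sequence of solutions whose parameters converge in the given range. Let $U_i$ be the compact region bounded by $\{\bv=s\}$, for a fixed large $s$. By Lemma \ref{ends}, the complements subconverge smoothly, with uniform decay. The maximum principle bounds $v$ and $|K|$ from above on $U_i$. Hence Lemma \ref{local} applies with $o_i\in\partial U_i$, and it only remains to bound the diameter of $U_i$.

Since $\ep v+1-\ep=R+|\na v|^2\ge0$, the function $v$ is also bounded below. Integrating $\Delta v\ge2\ep$ gives $\mu(U_i)\le C$. Let $z\in U_i$ have large distance $r$ from $\partial U_i$. A flow line of $\na v$ in $U_i$ travels a distance of at most $C\sqrt T$ in time $T$, because $\int|\na v|^2$ along it is bounded by the oscillation of $v$. Thus $B(z,1)$ stays in $U_i$ for a time $cr^2$, while its measure grows at an exponential rate of at least $2\ep$. It follows that $\mu(B(z,1))\le Ce^{-cr^2}$. On the other hand, \eqref{conf} and volume comparison give $\mu(B(z,1))\ge ce^{-Cr}$. So $r$ is bounded.
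\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{expander}}]
The Gaussian expander is a solution of type $\mathrm I_0$. By Propositions \ref{open} and \ref{closed}, solutions exist of type $\mathrm I_t$ for all $t\in[0,1]$, then of type $\mathrm{II}_\lambda$ for all $\lambda\in(0,1]$, and then of type $\mathrm{III}_\ep$ for all $\ep\in(0,1]$. By Lemma \ref{genuine} with $U=Q$, those of type III are genuine complete solitons on $M$. The cross-section of their model end is the boundary of $M$ with a metric of constant curvature one, that is, $\mathbb S^3/\Gamma$. The solution of type $\mathrm{III}_1$ is the required expander. It has $R>0$ by the strong maximum principle, since a complete Ricci-flat expander is $\mathbb R^4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Take solutions of type $\mathrm{III}_{\ep_i}$ with $\ep_i\to0$, and define $U_i$ as in the proof of Proposition \ref{closed}. By Lemmas \ref{ends} and \ref{local}, they subconverge, with base points on $\partial U_i$, to a complete circle-invariant steady soliton with $A\ge0$. The limit of $\partial U_i$ is a compact separating hypersurface. Its outer side is exponentially asymptotic to the Bryant soliton modulo $\Gamma$.

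A complete non-Ricci-flat steady gradient soliton has only one end, by Munteanu--Wang \cite[Theorem 4.2]{MW11}. Hence the inner side is compact, and it is diffeomorphic to $U_i$ for large $i$. So the limit is a soliton on $M$, and (1) holds.

By \eqref{Aeq}, the smallest eigenvalue of $A$ is $\D$-superharmonic. It is positive near infinity, so $A>0$ everywhere. Together with Theorem \ref{stable}, this proves (3).

By (1) and $R>0$, the balls $B(z,cR(z)^{-1/2})$ have uniformly bounded geometry after rescaling. This gives $\kappa$-noncollapsing. Summing the Sobolev inequalities of such balls over a cover of bounded multiplicity gives $\|u\|_{L^4}^2\le C\int(4|\na u|^2+Ru^2)$. By Jensen's inequality, $\nu(M,g)>-\infty$. The tangent flow at infinity is therefore cylindrical by Theorem \ref{known}. By \cite{BCDMZ21}, its cross-section is that of the necks at spatial infinity, namely $\mathbb S^3/\Gamma$. This proves (2).

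Finally, let $G$ be the identity component of the isometry group. The metric does not split, so $G$ preserves the proper function $f$. Hence $G$ is compact and acts effectively on a distant level set, which is diffeomorphic to $\mathbb S^3/\Gamma$. A closed $3$-manifold with finite non-abelian fundamental group admits no effective action of a $2$-torus, and every nontrivial action of $SU(2)$ on it is transitive. So if $\dim G>1$, then $\Gamma$ is isomorphic to a non-abelian subgroup of $SU(2)$, and its abelianization has order at most $4$. But the linking matrix of the three handles gives
\[
|H_1(\mathbb S^3/\Gamma;\mathbb Z)|=k_1k_2k_3\Big(1+\sum_{j=1}^3\frac1{k_j}\Big)\ge20.
\]
Thus $G$ is a circle, which proves (4).
\end{proof}

\end{document}
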